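\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\co}{\colon\thinspace}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Surface Groups are Generically Faithful}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the faithful representations of a closed orientable surface group of genus at least two are dense in its variety of representations into any nontrivial semisimple Lie group, real or $p$--adic. This extends a theorem of DeBlois and Kent about $\mathrm{PSL}_2$. For connected groups we also show that a representation is a limit of strongly dense ones unless it is maximal in a Hermitian factor not of tube type. This removes the genus bound from a theorem of Kim and Pansu and answers their question about exceptional groups.
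\end{abstract}

\section{Introduction}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq 2$, $\pi$ is its fundamental group, and $\K$ is $\R$ or a finite extension of $\mathbb{Q}_p$. If $G$ is a Lie group over $\K$, standard generators $x_1,\dots,x_{2g}$ of $\pi$ identify $\Hom(\pi,G)$ with a closed subset of $G^{2g}$, and we give it the resulting \textit{classical topology}. Answering a question of Goldman, DeBlois and Kent \cite{DK} proved that faithful representations are dense when $G$ is $\mathrm{PSL}_2(\R)$ or $\mathrm{PSL}_2(\C)$. Our main result is

\begin{thm}\label{main}
Let $G$ be a Lie group over $\K$ whose Lie algebra has a nonzero semisimple ideal. Then the faithful representations form a dense $G_\delta$ subset of $\Hom(\pi,G)$.
\end{thm}

\noindent Nothing is assumed about the genus, the center of $G$, or its group of components, and complex groups are included as real ones. It would not be enough to assume that $G$ is not solvable; see the end of section 4.

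When $G$ is connected and semisimple, more is true. Write $\Int(\fg)$ for the adjoint algebraic group of its Lie algebra $\fg$. Following \cite{BGGT}, call $\phi\co\pi\to G$ \textit{strongly dense} if $\Ad\phi(\Delta)$ is Zariski dense in $\Int(\fg)$ for every nonabelian subgroup $\Delta$ of $\pi$. For $\fg\neq0$, such a representation is faithful. A representation into a simple group of Hermitian type is \textit{maximal} if its Toledo invariant attains the Milnor--Wood bound in absolute value.

\begin{thm}\label{strong}
Let $G$ be a connected semisimple real Lie group. A representation $\pi\to G$ is a limit of strongly dense representations if and only if it has no maximal projection to a simple factor of $\Ad(G)$ that is Hermitian and not of tube type. If instead $G$ is the group of points of a connected semisimple algebraic group over a $p$--adic field, every representation is such a limit.
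\end{thm}

The necessity of the condition is due to Burger, Iozzi and Wienhard \cite{BIW}. Kim and Pansu proved the converse, with Zariski density in place of strong density, for groups of rank one \cite{KP1} and for classical groups \cite{KP2}, assuming $g\geq 2(\dim G)^2$. They expected the genus bound to be unnecessary, and asked in \cite{KP2} about the exceptional groups. Theorem \ref{strong} settles both points.

Faithful representations with dense image in connected semisimple Lie groups were constructed in \cite{BGSS}. For simply connected complex groups, the representation variety is irreducible, and its very general point is strongly dense because $\pi$ is residually free; see Breuillard, Guralnick and Larsen \cite{BGL}. Long, Reid and Wolff \cite{LRW} showed that generic Hitchin representations into $\mathrm{SL}_n(\R)$ are strongly dense, and Jung \cite{Jung} treated further split groups and orbifolds. For $\mathrm{PU}(2,1)$, faithful representations with certain Toledo invariants are found in \cite{DK}, where a stronger announcement by Gusevskii is also mentioned.

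Two difficulties remain in general. First, some components of the complex variety contain no representation that factors through a free group. We say that a \textit{general} point of a variety has a property if it holds off a proper closed subvariety, and a \textit{very general} point if it holds off countably many.

\begin{thm}\label{complex}
Let $\fg\neq0$ be a complex semisimple Lie algebra and $X$ an irreducible component of $\Hom(\pi,\Aut(\fg))$. A very general point of $X$ is faithful. If $X\subset\Hom(\pi,\Int(\fg))$, a very general point of $X$ is strongly dense.
\end{thm}

Second, unlike the case of $\mathrm{PSL}_2(\R)$, an open set of real points may lie entirely in the singular locus. Write $\fz(\phi)$ for the subalgebra of $\fg$ fixed by $\phi$, and call a subalgebra \textit{toral} if it is abelian and consists of semisimple elements. In place of the density of smooth points we use

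\begin{thm}\label{toral}
Let $\fg$ be a semisimple Lie algebra over $\K$. Then $\fz(\phi)$ is toral for all $\phi$ in an open dense subset of $\Hom(\pi,\Aut(\fg))$.
\end{thm}

These two theorems are proved in sections 2 and 3. In section 4 we combine them with the Baire Category Theorem to obtain Theorem \ref{main}, and the final section treats Theorem \ref{strong}. Bending along a separating curve and reading off a leading term is the method of \cite{DK} and of Shalen \cite{Sh}. The use of signatures on weight spaces comes from Goldman \cite{G85} and Kim and Pansu \cite{KP1}.

\section{Proof of Theorem \ref{complex}}

In this section $\fg$ is complex, $G=\Aut(\fg)$ and $N=\dim\fg$. Let $r\co G^{2h}\to G$ be the product of $h$ commutators. By Proposition 3.7 of \cite{G84}, its differential at $\sigma$, translated to the identity, satisfies
\begin{equation}\label{rank}
\operatorname{im} dr_\sigma=\fz(\sigma)^\perp ,
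\end{equation}
where the complement is taken for the Killing form $\kappa$.

Let $\gamma$ be any simple closed curve cutting $\Sigma$ into surfaces of genus $h_A=g-1$ and $h_B=1$. Write $\pi=A*_CB$ accordingly, with $C=\langle\gamma\rangle$.

\begin{lem}\label{dom}
For $D=A$ or $B$, restriction maps $X$ onto a dense subset of a component of $\Hom(D,G)=G^{2h_D}$.
\end{lem}

\begin{proof}
Let $c_D$ be the codimension of the closure of the image, and let $d_D=\dim\fz(\phi|_D)$ for general $\phi\in X$. By \eqref{rank}, the fiber of $X\to\Hom(B,G)$ has dimension at most $(2h_A-1)N+d_A$ at a general point. Since $X$ is locally a component of the zero set of $N$ equations, $\dim X\geq(2g-1)N$. Hence $c_B\leq d_A$, and in the same way $c_A\leq d_B$.

We claim that $c_D>d_D$ whenever $d_D>0$. Consider the elements $Y\in\fg$ whose orbit has a given dimension $k>0$. The centralizer of the semisimple part of $Y$ is a Levi subalgebra of codimension at most $k$, so its center has dimension at most $k/2$. Up to conjugacy there are finitely many Levi subalgebras, each with finitely many nilpotent orbits. So these $Y$ form a set of dimension at most $3k/2$, and the pairs $(\sigma,Y)$ with $\sigma\in\Hom(D,G)$ fixing $Y$ form a set of dimension at most
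\[ 3k/2+2h_D(N-k)<2h_DN. \]
If $d_D>0$, the pairs with $Y\neq0$ lying over the image of $X$ form a set of dimension at least $2h_DN-c_D+d_D$. The claim follows.

Thus $d_B>0$ would give $d_A>d_B$, and then $d_B>d_A$. So $d_B=0$, likewise $d_A=0$, and therefore $c_A=c_B=0$.
\end{proof}

A \textit{flag} is a Borel subalgebra of $\fg$. Flags form a variety of dimension $n$, say. Each component of $G$ is transitive on pairs of opposite flags, and the stabilizer of such a pair in $\Int(\fg)$ is a maximal torus. For an opposite pair, let $H(F,F')\in F\cap F'$ be the element on which every simple root of $F$ takes the value $1$. Note that $H(F',F)=-H(F,F')$.

\begin{lem}\label{triple}
If $\fg$ is simple and $F_1,F_2,F_3$ are general flags, then the elements $H(F_i,F_j)$ generate $\fg$.
\end{lem}

\begin{proof}
The condition is open, so one example suffices. Fix opposite flags $F_1,F_2$, with unipotent radicals $U,U^-$, and put $H=H(F_1,F_2)$. Choose simple root vectors with $[e_\alpha,f_\alpha]=\alpha^\vee$. Write a general $F_3$ as $uF_2=vF_1$ with $u\in U$ and $v\in U^-$. Let $u_\alpha$ and $v_\alpha$ be the coefficients of $e_\alpha$ in $\log u$ and of $f_\alpha$ in $\log v$.

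Our three elements are $H$, $uH$ and $vH$, up to sign. The algebra they generate is graded by $\ad H$. So it contains $e=\sum u_\alpha e_\alpha$, $f=\sum v_\alpha f_\alpha$ and
\[ [e,f]=\sum u_\alpha v_\alpha\,\alpha^\vee. \]
If the simple roots take distinct values on $[e,f]$, it contains every $e_\alpha$ and $f_\alpha$. It is therefore enough to show that, in rank at least two, the functions $u_\alpha v_\alpha$ of $F_3$ are linearly independent.

Fix $\alpha$, take $v=v'\exp(yf_\alpha)$ with $v'$ general subject to $v'_\alpha=0$, and let $y\to\infty$. Then $v_\alpha=y$, the other $v_\beta$ are constant, and $F_3$ tends to a general point of the Schubert divisor $Q=\overline{U^-s_\alpha F_1}$. In the chart $UF_2\cong U$, this divisor is the zero set of a polynomial $q(u)$: the matrix coefficient from the lowest to the highest weight vector in the fundamental module with highest weight $\varpi_\alpha$. The polynomial $q$ is homogeneous for the torus, of nonzero dominant weight $\varpi_\alpha-w_0\varpi_\alpha$. In particular $Q$ meets the chart. If $u_\alpha$ vanished on $Q$, then $q$ would be a multiple of a power of $u_\alpha$, and $\alpha$ would be dominant. This is false in rank at least two. So $u$ converges to a limit with $u_\alpha\neq0$. Thus $u_\alpha v_\alpha\to\infty$ while the other products stay bounded, which proves independence.
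\end{proof}

Let $O$ be the set of triples of pairwise opposite flags that, if $\fg$ is simple, also have the property in Lemma \ref{triple}. It is nonempty, Zariski open and $G$--invariant.

Say that a family $y_t\in G$ has \textit{type} $(F,F')$ if, as $t\to\infty$, the maps $y_t$ tend to the constant $F$ locally uniformly on the flags opposite to $F'$, and the maps $y_t^{-1}$ tend to $F'$ locally uniformly on the flags opposite to $F$. The following rules are immediate.
\begin{enumerate}
\item[(i)] If $F,F'$ are opposite, the cocharacter $t^{\ad H(F,F')}$ has type $(F,F')$.
\item[(ii)] If $y_t$ has type $(F,F')$, then $ay_tb$ has type $(aF,b^{-1}F')$ for $a,b\in G$. If also $z_t$ has type $(E,E')$ with $E$ opposite to $F'$, then $y_tz_t$ has type $(F,E')$.
\item[(iii)] If $y_t$ has type $(F,F')$ with $F,F'$ opposite, then for large $t$ it contracts a small ball about $F$. So $y_t\neq1$, and $y_t$ has an attracting fixed flag $F_t\to F$ and a repelling one $F_t'\to F'$.
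\end{enumerate}

For $D=A,B$, fix a finite set $S_D\subset D/C$ with at least three elements. A flag $F$ is \textit{good} for $\sigma\in\Hom(D,G)$ if it is fixed by $\sigma(\gamma)$ and the triple $(\sigma(d_1)F,\sigma(d_2)F,\sigma(d_3)F)$ lies in $O$ for all distinct $d_1C,d_2C,d_3C$ in $S_D$.

\begin{lem}\label{good}
For general $\phi\in X$ there are opposite flags $F,F'$ such that $F$ is good for $\phi|_A$ and $F'$ is good for $\phi|_B$.
\end{lem}

\begin{proof}
Fix a component of $\Hom(D,G)$ and a standard basis of $D$, in which $\gamma$ is cyclically reduced. To the basis elements and their inverses $s$ assign flags $E(s)$, with every triple of them in $O$. For each basis element $s$, let $\sigma_t(s)$ be the product of $t^{\ad H(E(s),E(s^{-1}))}$ with a constant element that fixes both flags and lies in the prescribed component of $G$. By (ii), the image of a reduced word $s_1\cdots s_k$ has type $(E(s_1),E(s_k^{-1}))$. So $\sigma_t(\gamma)$ has opposite attracting and repelling flags $F_t,F_t'$.

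A coset $dC$ determines the end $d\gamma^{\infty}$ of the Cayley tree, and distinct cosets determine distinct ends. If this end begins with the letter $s$, then for a large fixed $k$,
\[ \sigma_t(d)F_t=\sigma_t(d\gamma^k)F_t\longrightarrow E(s). \]
Any three distinct ends can be translated by an element of $D$ so that they begin with different letters. As $O$ is open and invariant, $F_t$ is good for large $t$. Attracting and repelling fixed points persist under perturbation. So the set of $\sigma$ for which $\sigma(\gamma)$ fixes a good flag and a flag opposite to it has nonempty classical interior. This set is constructible, and hence contains the general $\sigma$.

By Lemma \ref{dom}, it remains to show that for general $\sigma\in\Hom(B,G)$, \textit{every} flag fixed by $\sigma(\gamma)$ is good. We use flag coordinates in the manner of \cite{FG}. Consider the triples $(a,b,F)$ with $a,b$ in given components of $G$ and $aba^{-1}b^{-1}F=F$. Put $F_1=a^{-1}F$, $F_2=b^{-1}F$ and $F_3=a^{-1}F_2=b^{-1}F_1$, so that
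\[ a^{-1}(F,F_2)=(F_1,F_3)\quad\mbox{and}\quad b^{-1}(F,F_1)=(F_2,F_3). \]
Let $k,l\leq n$ be the lengths of the relative positions of $(F,F_2)$ and $(F,F_1)$. The four flags depend on at most $n+k+l+\min(k,l)$ parameters. Given them, $a$ and $b$ depend on at most $N-n-k$ and $N-n-l$ parameters. The total is at most $2N-n+\min(k,l)$, which is less than $2N$ unless $k=l=n$.

The locus $k=l=n$ is a bundle over an open set of quadruples of flags, with fiber a product of two tori. So it is irreducible of dimension $2N$. By the previous paragraph it contains triples with $F$ good, and goodness is Zariski open. Hence the triples with $F$ not good form a set of dimension less than $2N$, and the general $(a,b)$ occurs in none of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Choose $\phi,F,F'$ as in Lemma \ref{good}, with $\phi$ on no other irreducible component. Put $H=H(F,F')$ and $\lambda_t=t^{\ad H}$. Since $\phi(\gamma)$ fixes $H$, we can define representations $\phi_t$ by
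\[ \phi_t|_A=\phi|_A\quad\mbox{and}\quad\phi_t|_B=\lambda_t\,\phi|_B\,\lambda_t^{-1}. \]
They form an irreducible family through $\phi$, so they lie in $X$. Consider a word
\begin{equation}\label{word}
w=a_0b_1a_1\cdots b_\ell a_\ell,\qquad \ell\geq1,
\end{equation}
with $a_i\in A$, $b_i\in B-C$, $a_i\notin C$ for $0<i<\ell$, and $a_0C\neq a_\ell^{-1}C$. We always take $S_A$ and $S_B$ to contain $C$ and the cosets of all letters in the words at hand and of their inverses. Then $\lambda_t\phi(b_i)\lambda_t^{-1}$ has type $(F,F)$ by (i) and (ii). It follows that $\phi_t(w)$ has type
\[ (\phi(a_0)F,\ \phi(a_\ell)^{-1}F), \]
an opposite pair. By (iii), $\phi_t(w)\neq1$ for large $t$.

Given any $w\neq1$, we may choose $\gamma$ to cross its geodesic, by applying a high power of a pseudo-Anosov map to a curve that bounds a one-holed torus. A conjugate of $w$ then has the form \eqref{word}. So $w$ is killed only on a proper subvariety of $X$, which proves the first assertion.

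Now suppose that $X\subset\Hom(\pi,\Int(\fg))$ and, for the moment, that $\fg$ is simple. Let $w$ be as in \eqref{word} and $y_t=\phi_t(w)$. In the irreducible $\Int(\fg)$--module of highest weight $\varpi$, both $t^{-\varpi(H)}\lambda_t$ and $t^{-\varpi(H)}\lambda_t^{-1}$ converge to operators of rank one. The opposition conditions just used show that $t^{-2\ell\varpi(H)}y_t$ converges to an operator of rank one with nonzero trace. So the spectral radius of $y_t$ is comparable to $t^{2\ell\varpi(H)}$.

The element $y_t$ lies in the torus fixing its attracting and repelling flags. Let $\log|y_t|$ be the element of the Lie algebra of this torus on which each character $\chi$ takes the value $\log|\chi(y_t)|$. It is dominant for the attracting flag, so the estimate for all $\varpi$ gives
\begin{equation}\label{limit}
\frac{\log|y_t|}{2\ell\log t}\longrightarrow H\big(\phi(a_0)F,\ \phi(a_\ell)^{-1}F\big).
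\end{equation}
Moreover $\log|y_t|$ lies in the Lie algebra of the Zariski closure of $\langle y_t\rangle$, since every character that kills $y_t$ vanishes on it.

Let $\Delta$ be generated by noncommuting elements $x$ and $x'$, and choose $\gamma$ so that $x$ is hyperbolic on the Bass--Serre tree of $A*_CB$. As $C$ is malnormal in $A$ and $B$, no nontrivial element fixes two edges, so the stabilizer of an end is cyclic. Hence $z_1=x$, $z_2=x^{-1}$ and $z_3=x'xx'^{-1}$ have distinct attracting ends and distinct repelling ends. Let $o$ be the center of the tripod spanned by the attracting ends. After conjugating $\Delta$, the stabilizer of $o$ is $A$ or $B$. Conjugating $\phi_t$ by $\lambda_t^{-1}$ exchanges the roles of $(A,F)$ and $(B,F')$, so we may suppose that it is $A$.

Let $d_1C,d_2C,d_3C$ be the edges at $o$ pointing toward the three ends. For $i\neq j$ and a large $k$, put $w_{ij}=z_i^kz_j^{-k}$. Then $w_{ij}o$ lies beyond the edge $d_iC$, and $w_{ij}^{-1}o$ lies beyond $d_jC$. So $w_{ij}$ has the form \eqref{word} with $a_0C=d_iC$ and $a_\ell^{-1}C=d_jC$. By \eqref{limit}, the Lie algebra of the Zariski closure of $\phi_t(\Delta)$ contains elements converging to each $H(\phi(d_i)F,\phi(d_j)F)$. These limits generate $\fg$ because $F$ is good. Thus $\phi_t(\Delta)$ is Zariski dense for large $t$.

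By Burnside's theorem $\phi_t(\Delta)$ spans $\mathrm{End}(\fg)$, which is a Zariski open condition. An infinite subgroup of $\Int(\fg)$ that spans $\mathrm{End}(\fg)$ is Zariski dense, since the Lie algebra of its closure is a nonzero invariant subspace. So the very general point of $X$, being faithful, is Zariski dense on each of the countably many $\Delta$.

Finally, if $\fg$ is not simple, then $X$ is a product of components $X_j$ for the simple factors. Suppose the image of $\Delta$ is Zariski dense in each factor but not in the product. By Goursat's lemma, two of the projections agree on $\Delta$ up to an isomorphism, and so give $x$ the same characteristic polynomial. This polynomial is nonconstant on each $X_j$, by the estimate of the spectral radius. So the coincidence occurs only on a proper subvariety of $X$.
\end{proof}

\section{Proof of Theorem \ref{toral}}

Now $\fg$ is semisimple over $\K$, $G=\Aut(\fg)$ and $R=\Hom(\pi,G)$. Call $\phi_0\in R$ \textit{reductive} if the identity component of its Zariski closure is reductive. In that case $\fg$ is a semisimple $\pi$--module, $\fz=\fz(\phi_0)$ is the Lie algebra of a reductive algebraic group, and $\fg=\fz\oplus\fz^\perp$. The cup product and $\kappa$ define a symplectic form $\omega$ on $V=H^1(\pi,\fg)$, invariant under $\fz$. Define $\mu\co V\to\fz^*$ by
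\[ \mu(v)(Y)=\omega(Yv,v). \]
We need an equivariant version, over $\K$, of the quadratic local model of Goldman, Millson and Simpson \cite{GM,Si}, and we include a proof.

\begin{lem}\label{model}
Let $\phi_0$ be reductive. There are a polydisc $\mathbb{D}\subset V$ about $0$ and a map $\Phi\co\mathbb{D}\to G^{2g}$, given by convergent power series, such that $\Phi(0)=\phi_0$, each $d\Phi_0(v)$ is a cocycle representing $v$, and
\begin{enumerate}
\item[(a)] $\Phi(v)\in R$ if and only if $\mu(v)=0$;
\item[(b)] every representation near $\phi_0$ is conjugate to some $\Phi(v)$;
\item[(c)] $\fz(\Phi(v))=\{Y\in\fz\ |\ Yv=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $m=\log r$, defined near $R$ in $G^{2g}$. By \cite{Hu}, there is a closed, conjugation invariant, analytic $2$--form $\Omega$ near $R$ with two properties. Its contraction with the vector field generated by $Y\in\fg$ is $d\kappa(m,Y)$. On the cocycles at a point of $R$, it is a nonzero multiple of the cup product pairing. The form is the sum of an algebraic $2$--form in the Maurer--Cartan forms and the pullback by $m$ of a radial primitive of the Cartan $3$--form. So it makes sense over any $\K$. Its properties are identities between power series with coefficients in a finitely generated field, and hence follow from the complex case.

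Use the coordinates $(u_i)\mapsto(\exp(u_i)\phi_0(x_i))$, in which $\fz$ acts linearly. Choose a $\fz$--invariant splitting $\fg^{2g}=B^1\oplus V\oplus V'$, where $B^1$ is the space of coboundaries and $B^1\oplus V$ the space of cocycles. By \eqref{rank}, $dm$ maps $V'$ isomorphically onto $\fz^\perp$. So near $0$ the set
\[ M=\{u\in V\oplus V'\ |\ m(u)\in\fz\} \]
is an invariant analytic graph over $V$, tangent to $V$. We use $V$ as a coordinate on it. Then $\Omega|_M$ is closed and invariant, and its value $\Omega_0$ at the origin is nondegenerate.

Apply Moser's method. Let $\beta$ be the radial primitive of $\Omega|_M-\Omega_0$, and define $\xi_t$ by
\[ \iota_{\xi_t}\big(\Omega_0+t(\Omega|_M-\Omega_0)\big)=-\beta. \]
Every monomial $t^jv^\alpha$ in $\xi_t$ has $|\alpha|\geq j+2$, so every monomial in its flow has $|\alpha|>j$. The flow converges for small $(t,v)$, and therefore for $|t|\leq1$ and small $v$, over any $\K$. It commutes with $\fz$. Its time one map gives an equivariant parametrization $\Phi$ of $M$, tangent to the identity, with $\Phi^*\Omega=\Omega_0$.

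Integrating $d\kappa(m,Y)$ now shows that $\kappa(m(\Phi(v)),Y)$ is a fixed nonzero multiple of $\mu(v)(Y)$ for $Y\in\fz$. As $m(\Phi(v))\in\fz$, this proves (a). The vector fields of $\fz$ are tangent to the slice $V\oplus V'$, while those of $\fz^\perp$ frame a complement to it near the origin. This proves (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{toral}]
Let $d(\phi)$ be the number of trivial composition factors of the $\pi$--module $\fg$, and let $I\subset\K\pi$ be the augmentation ideal. Every element of $I$ kills the trivial factors, and by the Jacobson density theorem some element of $I$ acts as the identity on all the others. So $d(\phi)\geq k$ if and only if $\tau^k$ divides $\det(\phi(y)-\tau)$ for all $y\in I$. This condition is Zariski closed. Hence $d$ is locally constant on an open dense subset of $R$. Let $\phi$ lie in this subset.

By Kempf \cite{Ke}, the conjugates of $\phi$ under some cocharacter defined over $\K$ converge to a point $\phi_0$ whose orbit is Zariski closed. By Richardson \cite{Ri}, such a point is reductive. Put $\fz=\fz(\phi_0)$ and $k=\dim\fz$. Characteristic polynomials are unchanged in the limit, so $d(\phi)=d(\phi_0)=k$. By Lemma \ref{model}, $\phi$ is conjugate to some $\Phi(v)$ with $\mu(v)=0$, and $\fz(\phi)$ is conjugate into $\fz$. As $\fz$ is the Lie algebra of a reductive group, it is enough to show that $\fz'=[\fz,\fz]$ is zero. Suppose not.

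Inside $\Hom(\pi,\fz')\subset V$ consider the linear subspace
\[ \Lambda=\{u\ |\ u(x_1)=u(x_3)=\cdots=u(x_{2g-1})=0,\ \ \omega(Yu,v)=0\mbox{ for all }Y\in\fz'\}. \]
Counting equations,
\begin{equation}\label{big}
\dim\Lambda\geq(g-1)\dim\fz'.
\end{equation}
The center of $\fz$ kills $\Lambda$, and $\omega$ vanishes on pairs of homomorphisms that kill the odd generators. So $\mu$ vanishes on the whole linear space $\K v+\Lambda$, and $\Phi$ maps its intersection with $\mathbb{D}$ into $R$. The polynomial equations expressing $d\geq k$ hold near $v$, by the choice of $\phi$. By the identity theorem they hold on all of this intersection. In particular, for $u\in\Lambda$ and small $s$, the representation $\phi_s=\Phi(su)$ has $d(\phi_s)\geq k$.

\begin{claim}
For $u\in\Lambda$ and $x\in\pi$, the element $u(x)$ is nilpotent in $\fz'$.
\end{claim}

Let $P$ be the projection of $\fg$ onto $\fz$ along $\fz^\perp$. It is an isotypic projection, so $P=\phi_0(e)$ for some $e\in\K\pi$, necessarily of augmentation one. Put
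\[ y=(1-e)^2+(x-1)e\in I. \]
Then $\phi_0(y)=1-P$. Let a dot denote the derivative at $s=0$. Since $P(\phi_0(x)-1)=0$, we have $P\dot\phi(y)P=P\dot\phi(x)P$. The cocycle tangent to $\phi_s$ differs from $u$ by a coboundary, whose values lie in $\fz^\perp$, and $[\fz^\perp,\fz]\subset\fz^\perp$. So $P\dot\phi(x)P$ acts on $\fz$ as $\ad u(x)$. Writing $\phi_s(y)$ in blocks for $\fz\oplus\fz^\perp$, we find
\[ \det(\phi_s(y)-s\tau)=s^k\big(\det(\ad u(x)|_{\fz}-\tau)+O(s)\big). \]
The left side is divisible by $\tau^k$, and the claim follows.

A linear space $W$ of nilpotent elements of $\fz'$ has dimension less than $\frac12\dim\fz'$; this is a case of a Gerstenhaber type bound \cite{MR}. To see it, extend scalars and take a Borel subalgebra $\mathfrak b$ of $\fz'$ with nilradical $\fn$. Then $W\cap\mathfrak b=W\cap\fn$. As $W$ is isotropic for the Killing form of $\fz'$, its image in $\fz'/\mathfrak b\cong\fn^*$ annihilates $W\cap\fn$. So $\dim W\leq\dim\fn$.

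Applying this to the values of $\Lambda$ on each of $x_2,x_4,\dots,x_{2g}$ gives $\dim\Lambda<\frac g2\dim\fz'$. Since $g\geq2$, this contradicts \eqref{big}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first note that deformations can be lifted from a semisimple subalgebra.

\begin{lem}\label{lift}
Let $\phi$ be a representation of $\pi$ into any Lie group over $\K$. Let $\fs$ be a semisimple subalgebra of its Lie algebra, invariant under $\Ad\phi(\pi)$, and let $\sigma\co\pi\to\Aut(\fs)$ be the induced representation. Every representation $\sigma'$ near $\sigma$ is induced by a representation $\phi'$ with $\phi'(x_i)=\exp(u_i)\phi(x_i)$, where $u_i\in\fs$ and $u_i\to0$ as $\sigma'\to\sigma$.
\end{lem}

\begin{proof}
Every derivation of $\fs$ is inner, so $\sigma'(x_i)=\exp(\ad u_i)\sigma(x_i)$ with $u_i\in\fs$ small. Evaluated on the $\phi'(x_i)$, the surface relator is a product of exponentials of small elements of $\fs$. So it equals $\exp(u)$ for a small $u\in\fs$. It acts trivially on $\fs$, which forces $u=0$.
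\end{proof}

Return to $R=\Hom(\pi,\Aut(\fg))$, with $\fg\neq0$ semisimple over $\K$. Call $\phi$ \textit{typical} if, on a neighborhood of $\phi$, the fixed subalgebras are toral and of constant dimension. By Theorem \ref{toral} and semicontinuity, typical representations form an open dense set. For typical $\phi$, put $\fz=\fz(\phi)$, let $\fl$ be the centralizer of $\fz$ in $\fg$, and let $\fs=[\fl,\fl]$. Then $\fl$ is reductive, and both $\fl$ and $\fs$ are invariant under $\pi$.

\begin{lem}\label{baire}
If $\phi$ is typical and $\fs\neq0$, then $\phi$ is a limit of representations $\phi'$ that have $\fz(\phi')=\fz$ and act faithfully on $\fs$. If $\phi$ takes values in $\Int(\fg)$, we may take these actions on $\fs$ to be strongly dense.
\end{lem}

\begin{proof}
Since $\fz$ is central in $\fl$, the induced representation $\sigma\co\pi\to\Aut(\fs)$ fixes no nonzero vector. By \eqref{rank}, the relator map is a submersion at $\sigma$. Fix an embedding of fields $\K\subset\C$. Then $\sigma$ is a smooth point of the complex representation variety and lies on a single component $X$. The $\K$--points near $\sigma$ form a $\K$--analytic manifold of dimension $\dim X$, and each of its nonempty open subsets is Zariski dense in $X$. So proper subvarieties of $X$ meet it in nowhere dense sets.

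By Theorem \ref{complex} and the Baire Category Theorem, $\sigma$ is a limit of faithful representations $\sigma'$. If $\phi$ takes values in $\Int(\fg)$, it centralizes a torus with Lie algebra $\fz$. The centralizer of a torus is Zariski connected, so $\sigma$ takes values in $\Int(\fs)$, and we may take $\sigma'$ strongly dense. The lifts given by Lemma \ref{lift} fix $\fz$, and they fix nothing more because $\phi$ is typical.
\end{proof}

If $\K=\R$ and $\nu$ is an imaginary weight of $\fz$ on $\fg_\C$, the weight space $\fg_\nu$ carries the invariant Hermitian form $\kappa(Y,\overline{Y'})$. Then $H^1(\pi,\fg_\nu)$ also carries a Hermitian form, namely $i$ times the cup product.

\begin{lem}\label{definite}
Suppose that $\phi$ is typical and reductive, and that $\fz\neq0$. Then $\K=\R$, every nonzero weight $\nu$ of $\fz$ is imaginary, and $H^1(\pi,\fg_\nu)$ is definite of dimension $(2g-2)\dim\fg_\nu$.
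\end{lem}

\begin{proof}
The unital algebra generated by $\ad\fz$ is a product of fields. Let $E$ be a factor in which $\fz$ has nonzero image, and let $W$ be the corresponding summand of $\fg$. It is a $\pi$--module over $E$ without invariants or coinvariants, so
\[ \dim_EH^1(\pi,W)=(2g-2)\dim_EW. \]
There is no nonzero $v\in H^1(\pi,W)$ with $\mu(v)=0$. Otherwise, by Lemma \ref{model}, the representations $\Phi(sv)$ would approach $\phi$ and have smaller fixed subalgebras.

Taking adjoints for $\kappa$ sends $\ad Y$ to $-\ad Y$, and so defines an involution of our algebra. If it moved the factor $E$, then $W$ would be isotropic and $\mu$ would vanish on $H^1(\pi,W)$. So it restricts to a nontrivial involution of $E$, and $\kappa|_W$ is the trace of a Hermitian form over $E$. The cup product gives a skew-Hermitian form $\eta$ on $H^1(\pi,W)$ with
\[ \mu(v)(Y)=\operatorname{tr}_{E/\K}\eta(Yv,v). \]
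Therefore $\eta$ is anisotropic. For $\K=\R$ this is the assertion of the lemma.

Over a $p$--adic field, anisotropic Hermitian forms have dimension at most two. So $\dim_EW=1$, and $\pi$ acts on $W$ by a nontrivial character $\chi$. After a symplectic change of basis in homology, there is a splitting $\pi=A*_CB$ along a separating curve $\gamma$ with $\chi$ nontrivial on both $A$ and $B$. As $\chi(\gamma)=1$, there is a cocycle equal to $0$ on $A$ and to $\chi-1$ on $B$, and it is not a coboundary. Its class is dual to $\gamma$ equipped with a flat section. Since $\gamma$ can be pushed off itself, this class is isotropic, a contradiction.
\end{proof}

We shall use Meyer's signature formula \cite{Me}; see also \cite{KP1}. If a flat bundle $W$ over $\Sigma$ with a nondegenerate Hermitian form is split into positive and negative subbundles $W^\pm$, then, up to a universal sign,
\begin{equation}\label{meyer}
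\operatorname{sign}H^1(\pi,W)=2\big(\deg W^+-\deg W^-\big).
\end{equation}
The right side is a fixed multiple of the Toledo invariant of the holonomy in $\mathrm{U}(p,q)$, and is zero if $pq=0$. It comes from a bounded cohomology class \cite{BIW}, and so vanishes when the holonomy is amenable.

\begin{proof}[Proof of Theorem \ref{main}]
The faithful representations form a $G_\delta$ set, so we need only prove density. The sum of the semisimple ideals of the Lie algebra of $G$ is a semisimple ideal $\fg\neq0$, invariant under all automorphisms. By Lemma \ref{lift} we may assume that $G=\Aut(\fg)$. By Lemma \ref{baire}, it is then enough to show that $\fs\neq0$ for every typical $\phi$.

If $\fs=0$, then $\fl$ is a Cartan subalgebra normalized by $\phi(\pi)$, and $\fz\neq0$. A subgroup of finite index in $\phi(\pi)$ lies in a torus, so $\phi$ is reductive and its image is amenable. By Lemma \ref{definite}, $\K=\R$ and some $H^1(\pi,\fg_\nu)$ has nonzero signature. This contradicts \eqref{meyer}.
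\end{proof}

The theorem fails for the connected perfect group $G=\mathrm{SL}_2(\R)\ltimes W$, where $W$ is the sum of $m>6g$ copies of $\R^2$. A representation into $G$ consists of some $\sigma\co\pi\to\mathrm{SL}_2(\R)$ and a cocycle with values in $W$. If $\sigma$ is nontrivial, the coinvariants of $W$ have dimension at most $m$, so the cocycles form a space of dimension at most $2m(2g-1)+m$. The representations with $\sigma$ nontrivial thus form a semialgebraic set of dimension at most $6g+4gm-m<4gm$. Its closure cannot contain $\Hom(\pi,W)$, which has dimension $4gm$. So a nonempty open subset of $\Hom(\pi,G)$ consists of representations with abelian image.

\section{Strong Density}

We recall some facts about a simple real Lie algebra of Hermitian type \cite{Sa,BIW}. Normalize the Toledo invariant $\tau$ so that the Milnor--Wood inequality reads $|\tau|\leq1$. A \textit{diagonal disc} is a homomorphism $\delta$ from $\mathfrak{sl}_2(\R)$ onto the diagonal of a maximal polydisc. Composing a Fuchsian representation $\pi\to\mathrm{SL}_2(\R)$ with a holomorphic or an antiholomorphic diagonal disc realizes the two values $\tau=\pm1$. Put
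\[ h=\delta\begin{pmatrix}1&0\\0&-1\end{pmatrix}\quad\mbox{and}\quad Z=\frac12\,\delta\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \]
The eigenvalues of $\ad h$ lie in $\{0,\pm1,\pm2\}$, and $\pm1$ occur exactly when the algebra is not of tube type. In the tube case, $\ad Z$ vanishes on a maximal compact subalgebra and has eigenvalues $\pm i$ on its complement. Finally, every nonzero holomorphic homomorphism from $\mathfrak{sl}_2(\R)$ is the diagonal of a subpolydisc, and so is a diagonal disc if its centralizer is compact.

\begin{proof}[Proof of Theorem \ref{strong}]
Toledo invariants are locally constant. A maximal representation preserves a subdomain of tube type \cite{BIW}, so it is not Zariski dense in a group that is not of tube type. This proves necessity.

For the converse, Lemma \ref{lift} lets us replace $G$ by its adjoint group, and we may assume that $\phi$ is typical. If $\fz=0$, then $\fs=\fg$ and Lemma \ref{baire} finishes the proof. So suppose that $\fz\neq0$. We must show that $\K=\R$ and that $\phi$ is maximal in a Hermitian factor not of tube type.

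We have seen that $\fs\neq0$. By Lemma \ref{baire} we may assume that the action on $\fs$ is Zariski dense. The Zariski closure of $\phi(\pi)$ then lies between the centralizer of $\fz$ and its derived group. So $\phi$ is reductive, and Lemma \ref{definite} applies. In particular $\K=\R$. The algebra $\fz$ is the sum of its intersections with the simple ideals of $\fg$, so we pass to a factor where it is nonzero and assume that $\fg$ is simple. Then $\fg_\C$ is simple too, since otherwise $\fz$ would be a complex subspace and its weights could not all be imaginary.

The centralizer $L$ of $\fz$ in $G$ is connected, being the centralizer of a compact torus. So $\phi$ fixes the center of $\fl$, and $\fl=\fz\oplus\fs$. Let $\fs_j$ be the Hermitian simple ideals of $\fs$, and let $\tau_j$ be their Toledo invariants. Invariant $2$--forms on the symmetric space of $L$ are combinations of the K\"ahler forms of the $\fs_j$. By \eqref{meyer}, there are constants $c_{\nu j}$ such that for every $\psi\co\pi\to L$ and every nonzero weight $\nu$,
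\[ s_\nu(\psi):=\operatorname{sign}H^1(\pi,\fg_\nu)=\sum_jc_{\nu j}\,\tau_j(\psi). \]

Suppose that $\psi$ is the composition of a Fuchsian representation with a sum of diagonal discs in some of the $\fs_j$. Then $\fg_\nu$ is an orthogonal sum of modules $\Sym^m(\C^2)\otimes M_m$, with $M_m$ Hermitian. The flat bundle $\Sym^m(\C^2)$ splits into line bundles of degrees $(g-1)(m-2k)$, $0\leq k\leq m$, on which the form has alternating signs. By \eqref{meyer}, its cohomology has signature $0$ for even $m$ and $\pm(2g-2)(m+1)$ for odd $m$. Hence
\begin{equation}\label{bound}
|s_\nu(\psi)|\leq(2g-2)\dim\fg_\nu=|s_\nu(\phi)|,
\end{equation}
with equality only if every $m$ that occurs is odd and every $M_m$ is definite.

Choosing $\tau_j(\psi)$ to be the sign of $c_{\nu j}$ gives $\sum_j|c_{\nu j}|\leq|s_\nu(\phi)|$. So $|\tau_j(\phi)|=1$ for all $j$ in the set $J$ of indices for which some $c_{\nu j}$ is nonzero. Now let $\delta$ be the sum of diagonal discs in the $\fs_j$, $j\in J$, oriented so that the resulting $\psi$ has $\tau_j(\psi)=\tau_j(\phi)$ for $j\in J$. Define $h$ and $Z$ from $\delta$ as above. Equality holds in \eqref{bound} for all $\nu$, so $h$ has only odd eigenvalues on every $\fg_\nu$ with $\nu\neq0$.

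Order the weights by a general element of $\fz$, and let $\fu$ be the sum of the positive weight spaces. Then $\fg_\C=\overline{\fu}\oplus\fl_\C\oplus\fu$. The subspace $[\fu,\fu]$ of $\fu$ has only even eigenvalues, so it is zero. Thus $\fl_\C\oplus\fu$ is a parabolic subalgebra with abelian nilradical. It is therefore maximal, $\fz$ is a line, and $\fu$ is a single weight space. Also $\fl_\C=[\fu,\overline{\fu}]$ by simplicity, so $h$ has only even eigenvalues on $\fl$. Hence each $\fs_j$ with $j\in J$ is of tube type.

\begin{claim}
The eigenvalues of $h$ on $\fu$ are $\pm1$.
\end{claim}

Take roots for a Cartan subalgebra of $\fl_\C$ containing $h$. Let $\alpha,\beta$ be roots of $\fu$ on which $h$ takes its extreme values $m$ and $-m$. Any two roots of $\fu$ have nonnegative inner product, since $\fu$ is abelian. If they are not orthogonal, their difference is therefore zero or a root of $\fl$.

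Suppose that $\alpha\perp\beta$. An irreducible root system does not lie in the union of two hyperplanes, so some root $\epsilon$ is orthogonal to neither. If $\epsilon$ or $-\epsilon$ belongs to $\fu$, its differences with $\alpha$ and $\beta$ are roots of $\fl$. Otherwise $\epsilon$ is a root of $\fl$, and we choose its sign so that $(\epsilon,\alpha)<0$. Then $\alpha+\epsilon$ is a root of $\fu$ not orthogonal to $\beta$. In every case $\alpha-\beta$ is a sum of at most two roots of $\fl$. So $2m\leq4$, and $m=1$ as it is odd. This proves the claim.

Thus $\fu=\C^2\otimes M$ with $M$ definite. A simple ideal of $\fs$ other than the $\fs_j$, $j\in J$, commutes with $\delta$. It acts faithfully on $\fu$ because $\fg$ is simple, and hence acts faithfully and unitarily on $M$. So it is compact. It follows that $\ad Z$ has eigenvalues $0,\pm i$ on $\fl$, with $\kappa$ negative definite on its kernel and positive definite on its image.

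On $\fu$ the eigenvalues of $Z$ are $\pm i/2$, and the two eigenspaces are definite of opposite signs. Choose $Y\in\fz$ so that $Z+Y$ kills the negative one. Then $\ad(Z+Y)$ has eigenvalues $0,\pm i$ on all of $\fg$, and $\kappa$ is negative definite on its kernel and positive definite on its image. So $\fg$ is Hermitian, with complex structure given by $Z+Y$.

Since $Y$ commutes with $\delta$, the homomorphism $\delta$ is holomorphic. Its centralizer lies in $\fl$ and commutes with $Z$, and so is compact. Hence $\delta$ is a diagonal disc of $\fg$, and $\psi$ is maximal in $G$. As $h$ has the eigenvalue $1$, the algebra $\fg$ is not of tube type. Finally, on representations into $L$ the Toledo invariant of $G$ is a linear combination of the $\tau_j$, and every Hermitian ideal of $\fs$ has its index in $J$. So $\phi$ and $\psi$ have the same Toledo invariant, and $\phi$ is maximal.
\end{proof}

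\end{document}
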